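\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert#1\rVert}
\def\R{\mathbb R}

\begin{document}

\title{On radial Fourier multipliers of weak-type $(1,\,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A convolution operator is an average of translates of its kernel $K$. Since Minkowski's inequality fails in $L^{1,\infty}$, the condition $K\in L^{1,\infty}$ is in general far from sufficient for the weak-type $(1,\,1)$. We prove that, if $n\ge4$ and $m$ is a radial multiplier with compact support away from the origin, then
$$
T_m:L^1(\R^n)\longrightarrow L^{1,\infty}(\R^n)\quad\iff\quad K\in L^{1,\infty}(\R^n).
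$$
Without any assumption on the support, we characterize the radial multipliers that map $H^1$ into $L^{1,\infty}$ when $n\ge4$, and those of weak-type $(1,\,1)$ for every $A_1$ weight when $n\geq2$. We also construct a radial multiplier which is of weak-type $(1,\,1)$ on radial functions but not on $L^1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $m$ be a bounded function on $\R^n$, let $K=m^\vee$ and let $T_mf=(m\hat f)^\vee$. When does
\begin{equation}\label{weak}
T_m:L^1(\R^n)\longrightarrow L^{1,\infty}(\R^n)
\end{equation}
hold? Suppose first that $m$ has compact support. Then $K=T_mf$ for some Schwartz function $f$, so \eqref{weak} forces $K\in L^{1,\infty}$. On the other hand,
$$
T_mf=\int_{\R^n}K(\cdot-y)\,f(y)\,dy,
$$
and this condition would also be sufficient if $L^{1,\infty}$ were a Banach space. A trivial example shows what can go wrong: $K(x)=(1+|x|)^{-n}$ belongs to $L^{1,\infty}$, while $K*\chi_{B(0,R)}\ge c\log R$ on $B(0,R)$.

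The same obstruction appears for every average of operators of weak-type $(1,\,1)$. Baena-Miret and Carro \cite{BC} showed that it essentially disappears if the operators are of weak-type $(1,\,1)$ for all weights in the Muckenhoupt class $A_1$. Without weights, it is present even for averages of directional operators, as the recent counterexamples in \cite{CJW,LM} show. Our purpose is to prove that, for radial multipliers, testing on a point mass does decide the weak-type, and to find where this principle stops.

The motivating example is the Bochner--Riesz multiplier $(1-|\xi|^2)_+^{(n-1)/2}$. Its kernel is $O((1+|x|)^{-n})$ and is not integrable. Christ \cite{Ch} proved that it satisfies \eqref{weak}, Tao \cite{T} extended this to Riesz means on compact manifolds under a restriction hypothesis, and Vargas \cite{V} obtained the estimate for every $A_1$ weight. These results give sufficient conditions, and they use much more than the distribution function of the kernel.

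Let us recall what is known for $p>1$. Garrig\'os and Seeger \cite{GS} characterized the radial multipliers that are bounded on the radial functions of $L^p$, $1<p<\frac{2n}{n+1}$. Heo, Nazarov and Seeger then proved the following result (see \cite{Cl,Ki} for later developments).

\begin{theorem}[\cite{HNS}]\label{thm:HNS}
Let $n\ge4$ and $1<p<\frac{2n-2}{n+1}$, and let $m$ be radial. Then $T_m$ is bounded on $L^p(\R^n)$ if and only if it is bounded on the radial functions of $L^p(\R^n)$. If $m$ has compact support away from the origin, this happens if and only if $K\in L^p(\R^n)$.
\end{theorem}

The paper \cite{HNS} also treats the weak-type $(p,\,p)$ in this range and the Hardy spaces $H^p$, $p<1$. To our knowledge, no characterization was available for the target space $L^{1,\infty}$. Our first main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge4$ and let $m$ be a bounded radial function supported in a compact subset of $\R^n\setminus\{0\}$. Then $T_m$ is of weak-type $(1,\,1)$ if and only if $K\in L^{1,\infty}(\R^n)$. Moreover,
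$$
\norm{T_m}_{L^1\to L^{1,\infty}}\approx\norm{K}_{L^{1,\infty}},
$$
with constants depending only on $n$ and on the compact set.
\end{theorem}

To deal with arbitrary supports, fix a smooth radial function $\eta$, supported in $\{1/2\le|\xi|\le2\}$, such that $\sum_{k\in\mathbb Z}\eta(2^{-k}\xi)=1$ for $\xi\ne0$, and set
$$
K_k=\big(m\,\eta(2^{-k}\cdot)\big)^\vee,\qquad k\in\mathbb Z.
$$
On the Hardy space we obtain a characterization of all radial multipliers.

\begin{theorem}\label{thm:hardy}
Let $n\ge4$ and let $m$ be any bounded radial function. Then
$$
\norm{T_m}_{H^1\to L^{1,\infty}}\approx\sup_{k\in\mathbb Z}\norm{K_k}_{L^{1,\infty}}.
$$
\end{theorem}

Estimates from $H^1$ into $L^{1,\infty}$ were known for particular classes of rough operators \cite{Ch,ST,TW}. For $n\ge4$, Theorem \ref{thm:hardy} contains Christ's theorem on the lacunary spherical maximal operator and extends it to arbitrary averages of spheres with comparable radii (Corollary \ref{cor:lacunary}).

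On $L^1$, a new phenomenon occurs when infinitely many $K_k$ are present. Write $\lambda_F(h)=|\{|F|>h\}|$. A point mass looks at all the distribution functions $\lambda_{K_k}$ at the same height, but a Cantor measure looks at them at heights that increase with $k$. We therefore define
$$
N(m)=\sup\Big\{\sum_{k\in\mathbb Z}h_k\,\lambda_{K_k}(h_k):\ 0<h_k\le h_{k+1}\ \text{ for every }k\Big\}.
$$

\begin{theorem}\label{thm:global}
Let $n\ge4$.
\begin{enumerate}[\rm(i)]
\item For every bounded radial $m$, we have $\norm{T_m}_{L^1\to L^{1,\infty}}\lesssim N(m)$.
\item There is a bounded radial $m$, with $K\in L^{1,\infty}$ and $\sup_k\norm{K_k}_1<\infty$, such that $T_m$ is of weak-type $(1,\,1)$ on radial functions but not on $L^1$. In fact, there are $c,C>0$ and functions $f_J$, $J\geq1$, with
$$
\norm{f_J}_1=1,\qquad\norm{f_J}_\infty\le C^J,\qquad|\{|T_mf_J|\ge c\}|\ge cJ.
$$
\end{enumerate}
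\end{theorem}

Thus the second assertion of Theorem \ref{thm:HNS} survives at the endpoint, while the first one does not.

Finally, we identify the radial multipliers that satisfy the hypothesis of \cite{BC}, and also its limited range version. This result holds in every dimension $n\ge2$. If $K$ is a function away from the origin, let
$$
K^j=K\chi_{\{2^j\le|x|<2^{j+1}\}},\qquad[K]_q=\sup_{j\in\mathbb Z}2^{jn/q'}\norm{K^j}_q.
$$

\begin{theorem}\label{thm:weights}
Let $n\ge2$ and $0<\alpha\le1$, and let $m$ be a bounded radial function. The following are equivalent.
\begin{enumerate}[\rm(a)]
\item There is a nondecreasing function $\varphi$ such that, for every $u\in A_1$, $T_m:L^1(u^\alpha)\to L^{1,\infty}(u^\alpha)$ with norm at most $\varphi(\norm{u}_{A_1})$.
\item Away from the origin $K$ is a function, and $[K]_q<\infty$ whenever $1<q<\frac1{1-\alpha}$.
\end{enumerate}
\end{theorem}

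\begin{remark}
The unweighted positive results rest on the main $L^p$ inequality of \cite{HNS}, stated below as \eqref{HNS}. We apply it to a family of spherical shells selected according to the local mass of $f$, and we estimate the remaining shells by the size of their support. We do not settle the dimensions $n=2,3$. However, the proofs of Theorems \ref{thm:main}, \ref{thm:hardy} and \ref{thm:global}(i) work in any dimension $n\ge2$ in which \eqref{HNS} holds for one exponent $p\in(1,2)$. We do not characterize \eqref{weak} for arbitrary supports either: $N(m)<\infty$ is not necessary, as $m=1$ shows.
\end{remark}

All operators are initially defined on $L^2$. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the relevant parameters, and $A\approx B$ if $A\lesssim B\lesssim A$.

Section \ref{sec:prelim} contains the decomposition into shells and the technical lemmas. Theorems \ref{thm:main}, \ref{thm:hardy} and \ref{thm:global}(i) are proved in Section \ref{sec:main}. The counterexample and several applications are given in Section \ref{sec:examples}, and the last section is devoted to weights.

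\section{Preliminaries and technical lemmas}\label{sec:prelim}

We denote by $\mathcal D_k$ the family of dyadic cubes of side $2^{-k}$, and by $Q_k(x)$ the one that contains $x$. The Hardy--Littlewood maximal operator is $M$, and $M_rg=(M|g|^r)^{1/r}$. We shall use the following form of the lemma of Stein and N.~Weiss \cite{SW}:
\begin{equation}\label{SW}
\Big\Vert\sum_{i\ge0}F_i\Big\Vert_{L^{1,\infty}}\lesssim\sum_{i\ge0}\log(2+i)\,\norm{F_i}_{L^{1,\infty}}.
\end{equation}

\subsection{Decomposition into shells}
As in \cite{HNS}, fix a smooth radial function $\psi_\circ$, supported in $B(0,1/10)$, whose Fourier transform vanishes to order $20n$ at the origin and has no zeros in $\{1/4\le|\xi|\le4\}$. Put $\psi=\psi_\circ*\psi_\circ$ and $\psi_k=2^{kn}\psi(2^k\cdot)$.

Let $K_k$ be the kernel of any bounded radial multiplier supported in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$. There is a fixed radial Schwartz function $\zeta$ such that
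$$
K_k=\psi_k*\psi_k*\psi_k*\widetilde K_k,\qquad\widetilde K_k=2^{kn}\zeta(2^k\cdot)*K_k.
$$
For integers $l\ge0$, define
$$
S_{k,l}=\{l\le2^k|x|<l+1\},\qquad a_{k,l}=\sup_{S_{k,l}}|\widetilde K_k|,
$$
and
$$
K_{k,l}=\psi_k*\psi_k*\psi_k*(\widetilde K_k\chi_{S_{k,l}}).
$$
Then $K_{k,l}$ is supported in the $2^{-k}$-neighborhood of $S_{k,l}$, and $K_k=\sum_lK_{k,l}$ is a locally finite sum. Let
$$
\Lambda_k(h)=\sum_{l:\,a_{k,l}>h}|S_{k,l}|,\qquad h>0.
$$

\begin{lemma}\label{lem:peetre}
There is $c>0$ such that
\begin{equation}\label{Lambda}
\Lambda_k(h)\lesssim\sum_{i\ge0}2^{i/2}\lambda_{K_k}(c2^ih),\qquad h>0.
\end{equation}
If $\norm{K_k}_{L^{1,\infty}}\le A$, then for $h>0$, $p>1$ and $j\ge0$,
\begin{equation}\label{three}
\Lambda_k(h)\lesssim\frac Ah,\qquad\sum_{l:\,a_{k,l}\le h}a_{k,l}^p|S_{k,l}|\lesssim Ah^{p-1},
\end{equation}
\begin{equation}\label{block}
\sum_{2^j\le l+1<2^{j+1}}a_{k,l}|S_{k,l}|\lesssim A(j+1).
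\end{equation}
\end{lemma}

\begin{proof}
Peetre's inequality \cite{P} states that a bounded function $F$ with spectrum in $\{|\xi|\lesssim2^k\}$ satisfies
\begin{equation}\label{Peetre}
|F(x-y)|\lesssim(1+2^k|y|)^{2n}M_{1/2}F(x),\qquad x,y\in\R^n.
\end{equation}
Since $\widetilde K_k$ is radial, it follows that $a_{k,l}\lesssim M_{1/2}K_k(x)$ for every $x\in S_{k,l}$. By the weak-type $(1,\,1)$ of $M$,
$$
\Lambda_k(h)\lesssim h^{-1/2}\int_{\{|K_k|>ch\}}|K_k|^{1/2},
$$
and this gives \eqref{Lambda}. The first estimate in \eqref{three} is then immediate, and the second follows from
\begin{equation}\label{layer}
\sum_{l:\,a_{k,l}\le h}a_{k,l}^p|S_{k,l}|\le(2h)^p\sum_{i\ge1}2^{-ip}\Lambda_k(2^{-i}h).
\end{equation}
The $2^j$ shells in \eqref{block} have comparable measures. Hence, if we arrange them by decreasing $a_{k,l}$, the $i$-th term of the sum is $\lesssim A/i$.
\end{proof}

The decay of the Fourier transform of the measure on a sphere, together with the vanishing of $\hat\psi$ at the origin, gives
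\begin{equation}\label{fourier}
|\widehat{K_{k,l}}(\xi)|\lesssim a_{k,l}|S_{k,l}|\,(1+l)^{-\frac{n-1}2}\,|\hat\psi(2^{-k}\xi)|.
\end{equation}

\subsection{The inequality of Heo, Nazarov and Seeger}
Let $\sigma_r$ be the surface measure on the sphere of radius $r$ centered at the origin. It is proved in \cite[Corollary 3.2]{HNS} that, if $n\ge4$ and $1<p<\frac{2n-2}{n+1}$, then
\begin{equation}\label{HNS}
\Big\Vert\int_{\R^n}\int_1^\infty H(y,r)\,\sigma_r*\psi(\cdot-y)\,dr\,dy\Big\Vert_p^p\lesssim\int_{\R^n}\int_1^\infty|H(y,r)|^p\,r^{n-1}\,dr\,dy.
\end{equation}
We fix one such $p$ until the end of Section \ref{sec:main}. For us it is essential that $H$ need not be a tensor product.

\begin{lemma}\label{lem:Lp}
For any functions $g_{k,l}\in L^1(\R^n)$, with $k$ in a finite set,
$$
\Big\Vert\sum_{k,l}K_{k,l}*g_{k,l}\Big\Vert_p^p\lesssim\sum_{k,l}2^{-kn(p-1)}\,a_{k,l}^p\,|S_{k,l}|\,\norm{\psi_k*g_{k,l}}_p^p.
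$$
\end{lemma}

\begin{proof}
The inequality $\norm{\sum_k\psi_k*F_k}_r^r\lesssim\sum_k\norm{F_k}_r^r$ is trivial for $r=1$ and follows from Plancherel's theorem for $r=2$. By interpolation it holds for $r=p$. We apply it to
$$
F_k=\sum_l\psi_k*(\widetilde K_k\chi_{S_{k,l}})*(\psi_k*g_{k,l}).
$$
After a dilation, it suffices to estimate $F_0$. For the term $l=0$ we use Young's inequality. For the other terms we use \eqref{HNS} with $H(y,r)=\widetilde K_0(re_1)\,\psi*g_{0,l}(y)$ for $l\le r<l+1$.
\end{proof}

\subsection{An atomic decomposition}
Let $\Theta$ be a Schwartz function such that $\hat\Theta=1$ on $\{1/2\le|\xi|\le2\}$ and $\hat\Theta=0$ outside $\{1/4\le|\xi|\le4\}$. The following standard lemma is a discrete form of the decomposition in \cite{CMS}.

\begin{lemma}\label{lem:atoms}
Let $f\in H^1$ and $f_k=2^{kn}\Theta(2^k\cdot)*f$. Then $f_k=\sum_Qf_{Q,k}$, where $Q$ runs over the dyadic cubes of side $\ell(Q)\ge2^{-k}$, the terms have disjoint supports, $f_{Q,k}$ is supported in $Q$, and
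$$
\sum_k\norm{f_{Q,k}}_2^2\le\frac{c_Q^2}{|Q|},\qquad\sum_Qc_Q\lesssim\norm{f}_{H^1}.
$$
\end{lemma}

\begin{proof}
Let $Sf(x)^2=\sum_k2^{kn}\int_{Q_k(x)}|f_k|^2$. Then $\norm{Sf}_1\lesssim\norm f_{H^1}$ (see \cite{P}). Put $O_i=\{Sf>2^i\}$. Suppose $R\in\mathcal D_k$ and $f_k\not\equiv0$ on $R$. We assign to $R$ the largest $i$ such that $|R\cap O_i|>|R|/2$, and the largest dyadic cube $Q\supseteq R$ such that $|Q\cap O_i|>|Q|/2$. The cubes $R$ with a given pair $(i,Q)$ satisfy
$$
\sum_R\int_R|f_k|^2\le2\int_{Q\setminus O_{i+1}}(Sf)^2\le2\cdot4^{i+1}|Q|.
$$
Let $f_{Q,k}$ be the restriction of $f_k$ to the cubes of $\mathcal D_k$ assigned to $Q$. Let $c_Q=\sum2^{i+2}|Q|$, the sum being over those $i$ for which $(i,Q)$ occurs. Then $\sum_Qc_Q\lesssim\sum_i2^i|O_i|\lesssim\norm{Sf}_1$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

For $f\in L^2$, the series $T_mf=\sum_kK_k*f$ converges in $L^2$. Hence it is enough to obtain uniform estimates when $k$ runs over a finite set.

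\begin{proof}[Proof of Theorem \ref{thm:global}(i)]
By \eqref{Lambda}, every nondecreasing positive sequence $(h_k)$ satisfies
\begin{equation}\label{mono}
\sum_kh_k\Lambda_k(h_k)\lesssim\sum_{i\ge0}2^{-i/2}N(m)\lesssim N(m).
\end{equation}
Let $f\in L^1\cap L^2$ and $t>0$. For each dyadic cube with $f\chi_Q\ne0$, put
$$
h_Q=\frac t{\norm{f\chi_Q}_1}.
$$
Only these cubes will be considered. For almost every $y$ with $f(y)\neq0$, the sequence $k\mapsto h_{Q_k(y)}$ is defined and nondecreasing. Therefore \eqref{mono} gives, for every $i\ge0$,
\begin{equation}\label{count}
\begin{split}
\sum_k\sum_{Q\in\mathcal D_k}\Lambda_k(2^{-i}h_Q)&=\frac1t\int|f(y)|\sum_kh_{Q_k(y)}\,\Lambda_k(2^{-i}h_{Q_k(y)})\,dy\\
&\lesssim2^iN(m)\frac{\norm f_1}t.
\end{split}
\end{equation}
Now we split
$$
\sum_kK_k*f=\sum_k\sum_{Q\in\mathcal D_k}\sum_lK_{k,l}*(f\chi_Q)=B+G,
$$
where $B$ contains the terms with $a_{k,l}>h_Q$ and $G$ contains the others.

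Each term is supported in a set of measure $\lesssim|S_{k,l}|$. Thus, by \eqref{count} with $i=0$,
$$
|\{B\ne0\}|\lesssim\sum_k\sum_{Q\in\mathcal D_k}\Lambda_k(h_Q)\lesssim N(m)\frac{\norm f_1}t.
$$
To estimate $G$, let $g_{k,l}$ be the sum of the functions $f\chi_Q$ with $Q\in\mathcal D_k$ and $a_{k,l}\le h_Q$. The functions $\psi_k*(f\chi_Q)$ are supported in $3Q$ and are bounded by $C2^{kn}\norm{f\chi_Q}_1$, so
$$
\norm{\psi_k*g_{k,l}}_p^p\lesssim2^{kn(p-1)}\sum_{Q\in\mathcal D_k:\ a_{k,l}\le h_Q}\Big(\frac t{h_Q}\Big)^p.
$$
Using Lemma \ref{lem:Lp}, then \eqref{layer} and finally \eqref{count}, we obtain
$$
\norm G_p^p\lesssim t^p\sum_{i\ge1}2^{-ip}\sum_k\sum_{Q\in\mathcal D_k}\Lambda_k(2^{-i}h_Q)\lesssim t^{p-1}N(m)\norm f_1,
$$
because $p>1$. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $f$ is a Schwartz function with $\hat f=1$ on the given compact set, then $K=T_mf$, and this gives the necessity. Conversely, only a bounded number of the $K_k$ are nonzero. By \eqref{Peetre}, each of them is pointwise $\lesssim M_{1/2}K$. Since $M$ is bounded on $L^{2,\infty}$, we get
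$$
N(m)\le\sum_k\norm{K_k}_{L^{1,\infty}}\lesssim\norm K_{L^{1,\infty}},
$$
and Theorem \ref{thm:global}(i) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hardy}]
The functions $(\eta(2^{-k}\cdot))^\vee$ all have the same norm in $H^1$, and $T_m$ maps them to $K_k$. This proves one inequality.

For the other one, let $A=\sup_k\norm{K_k}_{L^{1,\infty}}$ and $f\in H^1\cap L^2$. We have $K_k*f=K_k*f_k$, and we decompose $f_k$ by Lemma \ref{lem:atoms}. That decomposition converges in $L^2$, so we may assume that only finitely many cubes occur. As in \cite{HNS}, we separate the shells of radius smaller than $\ell(Q)$ from the others:
$$
\sum_kK_k*f_k=\sum_QG_Q+\sum_{s\ge0}G^s,
$$
where
$$
G_Q=\sum_k\sum_{l<2^k\ell(Q)}K_{k,l}*f_{Q,k},\qquad G^s=\sum_k\sum_{Q\in\mathcal D_{k-s}}\sum_{l\ge2^s}K_{k,l}*f_{Q,k}.
$$

By \eqref{fourier} and \eqref{block}, $\sum_l|\widehat{K_{k,l}}(\xi)|\lesssim A|\hat\psi(2^{-k}\xi)|$. Hence
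$$
\norm{G_Q}_2^2\lesssim A^2\sum_k\norm{f_{Q,k}}_2^2\le\frac{A^2c_Q^2}{|Q|}.
$$
Since $G_Q$ is supported in a fixed dilate of $Q$, it follows that $\sum_Q\norm{G_Q}_1\lesssim A\norm f_{H^1}$.

Now fix $s\ge0$ and $t>0$. Each cube occurs in $G^s$ for at most one $k$. Put
$$
h_Q=\frac{2^{s(n-\frac12)}\,t}{c_Q},
$$
and write $G^s=B+G$, where $B$ contains the terms with $a_{k,l}>h_Q$. As $l\ge2^s$, the function $K_{k,l}*f_{Q,k}$ is supported in a set of measure $\lesssim2^s|S_{k,l}|$. By \eqref{three},
$$
|\{B\ne0\}|\lesssim\sum_Q\frac{2^sA}{h_Q}=2^{-s(n-\frac32)}\,\frac At\sum_Qc_Q.
$$
For fixed $k$ the cubes of $\mathcal D_{k-s}$ are disjoint. Moreover, by H\"older's inequality,
$$
\norm{f_{Q,k}}_p^p\le c_Q^p|Q|^{1-p}=c_Q^p\,2^{(k-s)n(p-1)}.
$$
Therefore Lemma \ref{lem:Lp}, Young's inequality and \eqref{three} give
$$
\norm G_p^p\lesssim\sum_Q2^{-sn(p-1)}\,c_Q^p\,A\,h_Q^{p-1}=2^{-s(p-1)/2}\,A\,t^{p-1}\sum_Qc_Q.
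$$
We conclude that $\norm{G^s}_{L^{1,\infty}}\lesssim2^{-s(p-1)/2}A\norm f_{H^1}$, and we can sum in $s$ by \eqref{SW}.
\end{proof}

\section{Examples and applications to average operators, multipliers and maximal operators}\label{sec:examples}

Throughout this section, $n\ge4$.

\subsection{A counterexample}

\begin{proof}[Proof of Theorem \ref{thm:global}(ii)]
Let $\mu_r$ be the uniform probability measure on the sphere of radius $r$. Let $D$ be a large constant and, for $j\ge1$, put
$$
\delta_j=D^{-j},\qquad r_j=(D/2)^{\frac j{n-1}},\qquad L_j=\delta_j^{-n}\psi(\cdot/\delta_j)*\mu_{r_j}.
$$
Note that $r_j^{n-1}\delta_j=2^{-j}$. The function $L_j$ is supported where $||x|-r_j|\le\delta_j/5$, and the larger shell $A_j=\{||x|-r_j|\le2\delta_j\}$ has measure $\approx2^{-j}$. With constants independent of $D$,
$$
|L_j|+\delta_j|\nabla L_j|\lesssim2^j,\qquad\norm{\widehat{L_j}}_\infty\lesssim(\delta_j/r_j)^{\frac{n-1}2},\qquad\norm{L_j}_2^2\approx2^j.
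$$
The last estimate comes from Plancherel's theorem and the asymptotics of $\hat\mu_1$. Hence there is $c>0$, independent of $D$, such that
\begin{equation}\label{big}
|\{|L_j|\ge2c\,2^j\}|\ge2c\,2^{-j}.
\end{equation}

Let $K=\sum_jL_j$ and $m=\hat K$. Then $m$ is bounded, and $|K|\lesssim\sum_j2^j\chi_{A_j}\in L^{1,\infty}$. By the cancellation and smoothness of $\psi$ and $\eta^\vee$,
$$
\norm{K_k}_1\lesssim\sum_j\min\big(2^k\delta_j,(2^k\delta_j)^{-1}\big)\lesssim1.
$$

\emph{Radial functions.} If $f$ is radial, then $f=\int_0^\infty\mu_\rho\,d\gamma(\rho)$ for a measure $\gamma$ with $\norm\gamma=\norm f_1$. The radii $\rho\le\delta_j$ contribute to $|L_j*f|$ at most $C2^j\chi_{A_j}\norm f_1$, and the sum in $j$ of these functions has norm $\lesssim\norm f_1$ in $L^{1,\infty}$. If $\rho>\delta_j$, then $L_j*\mu_\rho$ is supported in a set of measure $\lesssim\max(\rho,r_j)^{n-1}\min(\rho,r_j)$. By Plancherel's theorem, $\norm{L_j*\mu_\rho}_2^2\lesssim\delta_j^{n-2}(\rho r_j)^{1-n}$. Thus, by the Cauchy--Schwarz inequality,
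$$
\sum_{j:\,\delta_j<\rho}\norm{L_j*\mu_\rho}_1\lesssim\sum_{j:\,\delta_j<\rho}\Big(\frac{\delta_j}{\min(\rho,r_j)}\Big)^{\frac{n-2}2}\lesssim1.
$$
This proves the weak-type $(1,\,1)$ on radial functions.

\emph{Cantor measures.} Let $v_i=D^{\frac12-i}e_1$ and
$$
Y_j=\Big\{\sum_{i=1}^j\epsilon_iv_i:\ \epsilon_i\in\{0,1\}\Big\}.
$$
Let $f_J$ be the convolution of the uniform probability measure on $Y_J$ with the normalized characteristic function of $B(0,D^{-1/2}\delta_J)$. Then $\norm{f_J}_1=1$ and $\norm{f_J}_\infty\le C^J$. For each $j\le J$,
$$
f_J=2^{-j}\sum_{y\in Y_j}g_j(\cdot-y),
$$
where $g_j$ is a probability density supported in $B(0,3D^{-1/2}\delta_j)$. The function $L_j*g_j$ is supported in $A_j$ and differs from $L_j$ by $O(D^{-1/2}2^j)$. If $D$ is large, \eqref{big} shows that $|L_j*g_j|\ge c2^j$ on a set of measure at least $2c\,2^{-j}$.

We claim that the translates $y+A_j$, $y\in Y_j$, are almost disjoint. If $0<|z|\le1$ and $x\in A_j\cap(z+A_j)$, then $|2x\cdot z-|z|^2|\lesssim r_j\delta_j$. Thus $x/|x|$ lies in a band of width $O(\delta_j/|z|)$, and
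$$
|A_j\cap(z+A_j)|\lesssim2^{-j}\frac{\delta_j}{|z|}.
$$
Given $y\in Y_j$, there are $2^{j-i}$ points of $Y_j$ whose first different digit is the $i$-th, and they are at distance at least $|v_i|/2$ from $y$. So the part of $y+A_j$ covered by the other translates has measure
$$
\lesssim2^{-j}D^{-1/2}\sum_{i\le j}(2/D)^{j-i},
$$
which is at most $c\,2^{-j}$ if $D$ is large.

Consequently, $|L_j*f_J|\ge c$ on a set of measure at least $c$, for each $j\le J$. All the functions $L_j*f_J$, $j\geq1$, are supported in the disjoint annuli $\{||x|-r_j|\le1\}$. Hence $|\{|T_mf_J|\ge c\}|\ge cJ$.
\end{proof}

This example shows that the logarithm in the next result is optimal.

\begin{corollary}
If $m$ is bounded and radial and $\sup_k\norm{K_k}_{L^{1,\infty}}<\infty$, then
$$
|\{|T_mf|>t\}|\le C_m\int_{\R^n}\Phi\Big(\frac{|f|}t\Big),\qquad\Phi(s)=s\log(e+s).
$$
In this statement, $\Phi$ cannot be replaced by any Young function that is $o(s\log s)$ at infinity.
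\end{corollary}

\begin{proof}
Let $f=g+\sum_Qb_Q$ be the Calder\'on--Zygmund decomposition at height $t$. For $g$ we use the boundedness on $L^2$. For the bad part we use Theorem \ref{thm:hardy} and the classical estimate $\norm{b_Q}_{H^1}\lesssim\int_Q|f|\log(e+|f|/t)$. The last assertion follows by testing on the functions $f_J$.
\end{proof}

\subsection{Average operators and products}
Let $\{m_\theta\}$ be a uniformly bounded measurable family of radial multipliers supported in $\{1/2\le|\xi|\le2\}$, with kernels $K_\theta$, and let $P$ be a probability measure. Theorem \ref{thm:main} says that
$$
\Big\Vert\int T_{m_\theta}\,dP(\theta)\Big\Vert_{L^1\to L^{1,\infty}}\approx\Big\Vert\int K_\theta\,dP(\theta)\Big\Vert_{L^{1,\infty}}.
$$
So, in this class, the averaging problem of \cite{BC} reduces to the size of a single function. No weights are needed, and the conclusion is not restricted to characteristic functions.

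The composition of two multipliers of weak-type $(1,\,1)$ need not be of weak-type $(1,\,1)$, as the Hilbert transforms in two different variables show. Radial multipliers behave better.

\begin{corollary}
Let $m$ and $m'$ be bounded radial functions supported in $\{1/2\le|\xi|\le2\}$. Then
$$
\norm{T_mT_{m'}}_{L^1\to L^{1,\infty}}\lesssim\norm{T_m}_{L^1\to L^{1,\infty}}\,\norm{T_{m'}}_{L^1\to L^{1,\infty}}.
$$
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, we may assume that the kernels $K$ and $K'$ have norm one in $L^{1,\infty}$, and we have to bound $K*K'$ in $L^{1,\infty}$. Decompose both kernels into shells with $k=0$, and denote the corresponding numbers by $a_l$ and $a_i'$. The Fourier transform of $K_{0,l}*K'_{0,i}$ is radial, so \eqref{fourier} and Fourier inversion give
$$
|K_{0,l}*K'_{0,i}(x)|\lesssim a_l\,a_i'\,\Big(\frac{(1+l)(1+i)}{1+|x|}\Big)^{\frac{n-1}2}.
$$
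By symmetry we only consider $i\le l$.

If $l<2i+10$, this function is supported in $\{|x|\lesssim1+l\}$. Its $L^1$ norm is then
$$
\lesssim a_l|S_{0,l}|\;a_i'|S_{0,i}|\;(1+l)^{-\frac{n-3}2},
$$
and these quantities are summable by \eqref{block}.

If $l\ge2i+10$, the function is supported in the shells $S_{0,l+d}$ with $|d|\le i+5\le l/2$. For fixed $i$, the sum of these terms is therefore bounded by
$$
C\,a_i'(1+i)^{\frac{n-1}2}\sum_{|d|\le i+5}\ \sum_{l\ge2i+10}a_l\,\chi_{S_{0,l+d}}.
$$
By \eqref{three}, each inner sum has norm $\lesssim1$ in $L^{1,\infty}$. Applying \eqref{SW} in $d$ and then in $i$, we get the bound
$$
\sum_{i\geq0}a_i'|S_{0,i}|\,(1+i)^{-\frac{n-3}2}\log^2(2+i),
$$
which is $\lesssim1$ by \eqref{block}.
\end{proof}

\subsection{Lacunary maximal operators}
Given a measure $\nu$, define $\nu_j$ by $\widehat{\nu_j}(\xi)=\hat\nu(2^j\xi)$. When $\nu$ is the measure on a sphere, the next result is due to Christ \cite{Ch}. The general case does not follow from it by averaging, precisely because Minkowski's inequality is missing.

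\begin{corollary}\label{cor:lacunary}
Let $\nu$ be any finite radial measure carried by $\{1\le|x|<2\}$. Then
$$
\Big\Vert\sup_{j\in\mathbb Z}|\nu_j*f|\Big\Vert_{L^{1,\infty}}\lesssim\norm\nu\,\norm f_{H^1}.
$$
\end{corollary}

\begin{proof}
We may assume that $\nu$ is a probability measure. Let $\beta$ be a smooth radial probability density with compact support. We have $\sup_j|\beta_j*f|\lesssim Mf$, so it suffices to estimate $(\sum_j|(\nu-\beta)_j*f|^2)^{1/2}$. By the Paley--Zygmund inequality, it is enough to do so for the finite sums $\sum_j\pm(\nu-\beta)_j*f$, uniformly in the signs. By Theorem \ref{thm:hardy} and dilation invariance, we only have to bound $\sum_j\pm\,\eta^\vee*(\nu-\beta)_j$ in $L^{1,\infty}$.

The terms with $j<0$ are summable in $L^1$, and so are the terms $\eta^\vee*\beta_j$ with $j\ge0$. For $2^j\le l<2^{j+1}$ and $j\geq0$, let $I_l=[2^{-j}l,2^{-j}(l+1))$ and
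$$
b_l=2^{-j(n-1)}\,\nu(\{|x|\in I_l\}).
$$
The $I_l$ are the dyadic subintervals of $[1,2)$. With the convention that $S_{0,l}$ is empty for $l<0$,
$$
\sum_{j\ge0}|\eta^\vee*\nu_j|\lesssim\sum_{d\in\mathbb Z}(1+|d|)^{-3n}\sum_{l\ge1}b_l\,\chi_{S_{0,l+d}}.
$$
Given $h>0$, the intervals $I_l$ with $b_l>h$ form a finite family. The sum of $|I_l|^{1-n}$ over this family is at most twice the sum over its minimal members. These are disjoint, so the latter sum is at most $1/h$. Hence the inner sum above has norm $\lesssim(1+|d|)^{n-1}$ in $L^{1,\infty}$, and \eqref{SW} finishes the proof.
\end{proof}

\section{Weighted results in the full and limited ranges}

In this section $n\ge2$, and \eqref{HNS} is not used. Kernels with a rough radial factor go back to R.~Fefferman \cite{F}. For the sufficiency we follow a known scheme. As in \cite{Ch,CR}, the convolution of two rough pieces of the kernel has some regularity. As in \cite{V,FS}, the weights are then introduced by interpolation with change of measure.

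For $s\ge0$, let
$$
\mathcal N_sg(x)=\sup_{j\in\mathbb Z}\ \sup_{y,z\in B(x,2^{j-s})}|K^j*g(y)-K^j*g(z)|,\qquad\mathcal Ng=\sum_{s\ge0}\mathcal N_sg.
$$
By H\"older's inequality,
\begin{equation}\label{trivial}
\mathcal N_sg\lesssim[K]_q\,M_{q'}g.
\end{equation}

\begin{lemma}\label{lem:N}
Let $K$ be radial, with $[K]_q<\infty$ for some $1<q<\infty$. If $\max(2,q')<r<\infty$ and $v\in A_{r/q'}$, then $\mathcal N$ is bounded on $L^r(v)$.
\end{lemma}

\begin{proof}
Suppose first that $[K]_\infty\le1$. Let $i\le j$ and $F=K^j*\overline{K^i}$. Clearly $|F|\lesssim2^{-jn}$. We claim that
\begin{equation}\label{holder}
|F(x)-F(x')|\lesssim2^{-jn}\tau^{1/2},\qquad\tau=\frac{|x-x'|}{\min(|x|,2^i)}.
\end{equation}
We may assume that $\tau$ is small. Let $a=|x|$ and $b=|x'|$, and write $K^j(y)=\kappa(|y|^2)$. For $\rho\approx2^i$, the mean of $K^j$ on the sphere of center $x$ and radius $\rho$ is
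$$
\int\kappa(a^2+\rho^2-2a\rho\,\theta)\,\omega(\theta)\,d\theta,\qquad\omega(\theta)=c_n(1-\theta^2)^{\frac{n-3}2}\chi_{(-1,1)}(\theta).
$$
The mean on the sphere of center $x'$ is the same integral with $\omega(\theta)$ replaced by
$$
\frac ab\,\omega\Big(\frac ab\,\theta+\frac{b^2-a^2}{2b\rho}\Big).
$$
This affine change of variable is within $O(\tau)$ of the identity. On $(-1,1)$ we have $\omega(\theta)\lesssim(1-|\theta|)^{-1/2}$ and $|\omega'(\theta)|\lesssim(1-|\theta|)^{-3/2}$. Hence the two densities differ by $O(\tau^{1/2})$ in $L^1$, and \eqref{holder} follows by integrating in $\rho$.

Now we linearize $\mathcal N_s$. Choose measurable functions $j(x)$ and $y(x),z(x)\in B(x,2^{j(x)-s})$, and put
$$
k_x=K^{j(x)}(y(x)-\cdot)-K^{j(x)}(z(x)-\cdot),\qquad Ug(x)=\int k_x\,g.
$$
Suppose that $j(x')\le j(x)=j$. Then $\langle k_x,k_{x'}\rangle$ is $O(2^{-jn})$, and it vanishes unless $|x-x'|\lesssim2^j$. If $|x-x'|\ge4\cdot2^{j-s/2}$, we apply \eqref{holder} to the difference between $y(x')$ and $z(x')$. In this case $\tau\lesssim2^{-s/2}$, so $|\langle k_x,k_{x'}\rangle|\lesssim2^{-jn}2^{-s/4}$. Therefore
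$$
\norm{U^*g}_2^2\le2\iint_{j(x')\le j(x)}|\langle k_x,k_{x'}\rangle|\,|g(x)|\,|g(x')|\,dx'\,dx\lesssim2^{-s/4}\int|g|\,Mg.
$$
Thus $\mathcal N_s$ has norm $\lesssim2^{-s/8}$ on $L^2$. Interpolating with the trivial bound on $L^\infty$, it has norm $\lesssim2^{-s/(4r)}$ on $L^r$.

In the general case we may assume that $[K]_q=1$. Choose $1<q_0<q$ with $q_0'<r$, and split each $K^j$ at the height $2^{s/(8r)}2^{-jn}$. This gives $K=K'+K''$, where both parts are radial and
$$
[K']_\infty\le2^{\frac s{8r}},\qquad[K'']_{q_0}\le2^{-\frac s{8r}(\frac q{q_0}-1)}.
$$
Using the first case for $K'$ and \eqref{trivial} for $K''$, we see that the norm of $\mathcal N_s$ on $L^r$ decays geometrically in $s$.

Finally, $v^{1+\varepsilon}\in A_{r/q'}$ for some $\varepsilon>0$. By \eqref{trivial}, the operators $\mathcal N_s$ are uniformly bounded on $L^r(v^{1+\varepsilon})$. Interpolation with change of measure, applied to their linearizations, gives geometric decay on $L^r(v)$.
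\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
(a)$\Rightarrow$(b). Fix $j\in\mathbb Z$ and $0<\theta<1$. Let $f\ge0$ be a smooth function of integral one supported in $B(0,2^{j-1})$. For $t>0$, let
$$
E=\{2^j\le|x|<2^{j+1}:\ |T_mf(x)|>t\},
$$
and suppose that $|E|>0$. The weight $u=(M\chi_E)^\theta$ satisfies $\norm u_{A_1}\le C_\theta$. Moreover, $u=1$ almost everywhere on $E$, and $u\lesssim(2^{-jn}|E|)^\theta$ on the support of $f$. By (a),
$$
t\,|E|\le C\,(2^{-jn}|E|)^{\alpha\theta}.
$$
It follows that, for $1<q<\frac1{1-\alpha\theta}$, the $L^q$ norm of $T_mf$ on the annulus is at most $C2^{-jn/q'}$, with $C$ independent of $j$ and $f$. We let $f$ run over an approximate identity, so that $T_mf\to K$ in the sense of distributions. Since $\theta<1$ is arbitrary, (b) follows.

(b)$\Rightarrow$(a). Let $u\in A_1$ and $w=u^\alpha\in A_1$. There is $\gamma>1$ such that $u^\gamma\in A_1$. Choose $q$ with $1<\alpha q'<\gamma$, so that $[K]_q<\infty$. Then choose $r>\max(2,q')$ so large that
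$$
\alpha\,\frac{r-1}{r/q'-1}\le\gamma,
$$
and put $v=w^{1-r}$. The weight $v^{1-(r/q')'}$ is a power of $u$ with exponent in $(0,\gamma]$, so it belongs to $A_1$. Hence $v\in A_{r/q'}$, and Lemma \ref{lem:N} applies. Below, the constants depend on $u$ only through an upper bound for $\norm u_{A_1}$.

Let $f$ be bounded with compact support, and let $f=g+\sum_Qb_Q$ be its Calder\'on--Zygmund decomposition at height $t$ with respect to Lebesgue measure. For each $Q$, let $i=i(Q)$ be the least integer with $2^i>\operatorname{diam}Q$, and let $Q^*$ be the $2^i$-neighborhood of $Q$. Put $O=\bigcup Q^*$. Since $w\in A_1$, we have $w(O)\lesssim\norm f_{L^1(w)}/t$.

Outside $Q^*$, $T_mb_Q=\sum_{j\ge i}K^j*b_Q$. Let $\phi$ be bounded, compactly supported and zero on $O$. As $K$ is even and $b_Q$ has mean zero,
$$
\Big|\int\sum_QT_mb_Q\;\phi\Big|\le\sum_Q\norm{b_Q}_1\inf_Q\mathcal N\phi\lesssim t\int_O\mathcal N\phi\lesssim t\,w(O)^{1/r'}\norm\phi_{L^r(v)}.
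$$
By duality and Chebyshev's inequality,
\begin{equation}\label{bad}
w\Big(\Big\{\Big|\sum_QT_mb_Q\Big|>t\Big\}\Big)\lesssim w(O)\lesssim\frac{\norm f_{L^1(w)}}t.
\end{equation}
When $w=1$, \eqref{bad} and the boundedness on $L^2$ show that $T_m$ is of weak-type $(1,\,1)$. So $T_m$ is bounded on $L^s$ for every $1<s<\infty$.

It remains to treat $g$ for a general weight. Let $\phi$ be bounded with compact support, let $Q$ be any cube, and define $i$ and $Q^*$ as before. On $Q$,
$$
T_m\phi=T_m(\phi\chi_{Q^*})-\sum_{j\ge i}K^j*(\phi\chi_{Q^*})+\sum_{j\ge i}K^j*\phi.
$$
For the first term we use the boundedness on $L^{q'}$. The second one has a bounded number of nonzero summands, each of them $\lesssim\inf_QM_{q'}\phi$. The oscillation of the third one on $Q$ is at most $\inf_Q\mathcal N\phi$. Hence the sharp maximal function satisfies
$$
M^\sharp(T_m\phi)\lesssim M_{q'}\phi+\mathcal N\phi.
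$$
Since $T_m\phi\in L^2$ and $v\in A_r$, the weighted Fefferman--Stein inequality $\norm{T_m\phi}_{L^r(v)}\lesssim\norm{M^\sharp(T_m\phi)}_{L^r(v)}$ applies. Together with Lemma \ref{lem:N}, it shows that $T_m$ is bounded on $L^r(v)$, and by duality on $L^{r'}(w)$. Therefore
$$
w(\{|T_mg|>t\})\lesssim t^{-r'}\int|g|^{r'}w\lesssim\frac1t\int|g|\,w\lesssim\frac{\norm f_{L^1(w)}}t.
$$
This estimate and \eqref{bad} give (a).
\end{proof}

\end{document}
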